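# The Hofer injectivity radius of surfaces: mean curvature flow, contractible balls and the girth of equators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the injectivity radius conjecture of Lalonde and Savelyev, in its strong form, for every closed surface. Small Hofer balls in $\operatorname{Ham}(S^2)$ are contractible, and in positive genus all Hofer balls are contractible. The proof rests on a smoothing property of Lagrangian mean curvature flow: at each positive time it is continuous from the Hofer topology to the $C^\infty$ topology. It follows that these two topologies give the same homotopy type to every Hofer open subset of the Hamiltonian group of a surface. We also show that the sphere of great circles has positive Hofer girth, answering a question of Savelyev.

## 1. Introduction

The Hamiltonian group $\operatorname{Ham}(M,\omega)$ of a closed symplectic manifold carries Hofer's bi-invariant metric $d$, see [5], [7]. A path generated by $H_s$ has length $\int \operatorname{osc}H_s\,ds$, where $\operatorname{osc}=\max-\min$. We write
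$$\|\phi\|=d(\mathrm{id},\phi),\qquad B(\rho)=\{\phi:\|\phi\|<\rho\}.$$

This metric has no exponential map, and an arbitrarily small ball contains maps that are $C^0$-far from the identity. Lalonde and Savelyev [8] nevertheless conjectured that $B(\rho)$ is contractible for small $\rho$. This is the *strong* form of their injectivity radius conjecture. The *weak* form asks only for a contraction of $B(\rho)$ inside the whole group. We settle the strong form in dimension two.

**Theorem 1.1.** *Let $(\Sigma,\omega)$ be a closed connected surface with an area form.*

1. *If $\Sigma=S^2$, there is $\rho_0>0$ such that $B(\rho)$ is contractible for all $0<\rho\le\rho_0$.*
2. *If $\Sigma$ has positive genus, then $B(\rho)$ is contractible for all $\rho>0$.*

*Both statements hold in the $C^\infty$ topology and in the Hofer topology.*

It is shown in [8] that loops in a small ball of $\operatorname{Ham}(S^2)$ contract in the group. The closest earlier result is due to Savelyev [15]. Using foliations by holomorphic curves, he proved that the space of sufficiently short Hamiltonian *loops* of a surface is contractible. For balls there is a further difficulty: each point of $B(\rho)$ is the end of a short path, but there is no evident way to choose these paths continuously. To our knowledge even the weak form was open for $S^2$, and the strong form was not known for any closed surface.

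### 1.1. Hofer topology vs smooth topology

Let $\mathcal E$ be the space of oriented equators of $S^2$, meaning smooth embedded circles that bisect the area. It carries the Lagrangian Hofer metric [1]. Let $\mathcal L$ stand for either $\operatorname{Ham}(\Sigma)$ or $\mathcal E$. For $U\subset\mathcal L$ we write $U_\infty$ and $U_{\mathrm H}$ for $U$ with the $C^\infty$ topology and the Hofer topology.

Give the surface a metric of constant curvature $\lambda$ with area form $\omega$. Mean curvature flow, of graphs in the first case and of curves in the second, defines a semiflow $\Phi_t$ on $\mathcal L$.

**Theorem 1.2.**

1. *$d(\Phi_tL,\Phi_tL')\le e^{\lambda t}d(L,L')$ for all $L,L'\in\mathcal L$.*
2. *The map $\Phi:(0,\infty)\times\mathcal L_{\mathrm H}\to\mathcal L_\infty$ is continuous.*
3. *For every Hofer open $U\subset\mathcal L$, the identity $U_\infty\to U_{\mathrm H}$ is a homotopy equivalence.*

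So Smale's theorem [16] survives the passage to the Hofer topology, and even to the completion.

**Corollary 1.3.** *The inclusion $SO(3)\to\operatorname{Ham}(S^2)_{\mathrm H}$ is a homotopy equivalence. The Hofer completion of $\operatorname{Ham}(S^2)$ is locally contractible and weakly equivalent to $SO(3)$. In positive genus the completion is contractible.*

Part 2 of Theorem 1.2 comes from a quantitative statement, Lemma 3.3. Roughly, a Hofer perturbation of size $s$ can spoil the curvature bounds of a flow only for a time proportional to $s$. Such a waiting time appears in the work of Sobnack and Topping [18] on graphical curve shortening flow in the plane, where the role of $s$ is played by the area under the graph. Our proof is different, and the estimate holds in any dimension as long as the flows exist.

### 1.2. An application to the girth of equators

Normalize $S^2$ to have area $1$. The *girth* of a class in $\pi_k(\mathcal E)$ is the infimum of the Hofer diameters of its representatives. The sphere of great circles generates $\pi_2(\mathcal E)$ and has diameter $1/2$. Rosenfeld Rauch [13] showed that its girth is at most $1/3$.

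Savelyev [14, Section 1.3] contrasts this flexibility with the rigidity that quantum Maslov classes detect in the loop space of $\mathcal E$, and raises the possibility that the girth is zero. Essentially the same question is posed in [8]. The girth is not zero, and one lower bound works in all degrees.

**Theorem 1.4.** *There is $\rho_1>0$ such that every continuous map into $\mathcal E_\infty$ whose image has Hofer diameter less than $\rho_1$ is null-homotopic. In particular every non-zero class in $\pi_k(\mathcal E)$, for every $k$, has girth at least $\rho_1$.*

**Remark 1.5.** We do not find the optimal $\rho_0$ or $\rho_1$. The essential loop of rotations shows that $\rho_0\le\frac12\operatorname{area}(S^2)$. We make no claim about the conjecture in higher dimensions, where long time existence of the flow is not available.

## 2. Outline

We treat the two spaces together, as spaces of Lagrangians in a Kähler–Einstein manifold $(X,\Omega,J,g)$, with $\operatorname{Ric}=\lambda g$ and $\Omega=g(J\cdot,\cdot)$.

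- For $\mathcal L=\operatorname{Ham}(\Sigma)$, take $X=\Sigma\times\Sigma$ with the product metric and $\Omega=\omega_2-\omega_1$, where $\omega_i$ is pulled back from the $i$-th factor. A map is identified with its graph, and $Z$ denotes the diagonal.
- For $\mathcal L=\mathcal E$, take $X=S^2$ and let $Z$ be a great circle.

A smooth path $L_s$ in $\mathcal L$ has normal velocity $J\nabla H$ for a function $H$ on $L_s$, called its *Hamiltonian*. In both cases the Hofer length is $\int\operatorname{osc}_{L_s}H\,ds$. For equators this gives the same metric as the definition by ambient isotopies, since a function on $L_s$ extends to $X$ with the same range.

We use the following known result.

**Theorem 2.1** (Wang [19, Theorem A and Proposition 2.1]; Gage [2], Grayson [4]). *The mean curvature flow of the graph of an area preserving diffeomorphism of a closed surface of constant curvature exists smoothly for all time, and consists of such graphs. The curve shortening flow of an equator of the round sphere exists smoothly for all time, and consists of equators.*

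We check in Section 3.1 that Hamiltonian maps stay Hamiltonian. By standard parabolic theory, $\Phi:[0,\infty)\times\mathcal L_\infty\to\mathcal L_\infty$ is continuous and takes smooth families to smooth families.

In Section 3 we state the main lemma and deduce Theorems 1.2 and 1.4. The lemma is proved in Section 4.

On the sphere, $\Phi_t$ cannot contract a ball, since it fixes all rotations and may expand distances at rate $\lambda$. We therefore make the sphere very large, so that $\lambda$ is small, and add a damping term of fixed strength near the identity. The damping shortens the initial piece of any path from the identity by a definite amount. For paths that are short relative to the area, this outweighs the expansion of the rest. Section 5 shows that the damped flow exists for all time, and Section 6 proves Theorem 1.1. Routine interior estimates are in Appendix A.

## 3. The two flows and their linearization

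### 3.1. Graded Lagrangians

This material is standard, compare [12], [17]. Here $X$ may be any closed Kähler–Einstein manifold.

Let $\operatorname{Gr}\to X$ be the bundle of oriented Lagrangian planes. The Levi-Civita connection splits a tangent vector to $\operatorname{Gr}$ at a plane $P$ into a pair $(v,S)$, with $v\in TX$ and $S$ a symmetric form on $P$. This gives $\operatorname{Gr}$ a metric. Set $\alpha(v,S)=\operatorname{tr}S$. This is the pull-back of the connection form of $\det_{\mathbb C}TX$, so
$$d\alpha=-\lambda\Omega .$$

Let $F:N\times B\to X$ be a smooth family of oriented Lagrangians, with $N$ closed and connected. Let $\Gamma:N\times B\to\operatorname{Gr}$ be its Gauss map and $A$ the second fundamental form. The symbols $\nabla,\Delta$ refer to the induced metrics. For a coordinate $s$ on $B$, let $D_s$ be the lift of $\partial_s$ to $N\times B$ for which $F_*D_s$ is normal to the Lagrangian. If $v$ is tangent to the Lagrangian and $F_*D_s=J\nabla H$, then
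$$\Gamma_*v=\big(v,\langle A(\cdot,\cdot),Jv\rangle\big),\qquad \Gamma_*D_s=(J\nabla H,\nabla^2H).\tag{3.1}$$

A *grading* of $L$ is a function $\theta$ with $d\theta=\Gamma^*\alpha$ on $L$. By (3.1) this means that the mean curvature vector is $J\nabla\theta$.

Under a variation $V$, the class $[\Gamma^*\alpha]\in H^1(N)$ changes at the rate $-\lambda[\iota_V\Omega]$. So it is constant along Hamiltonian paths, and every $L\in\mathcal L$ admits a grading, because $Z$ is minimal. Along mean curvature flow the rate is $\lambda[\Gamma^*\alpha]$. The class therefore stays zero, the flow is Hamiltonian, and it preserves $\mathcal L$.

Now consider a graded family with parameters $(s,t)$, with Hamiltonian $H$ in the $s$ direction and $w$ in the $t$ direction. Put $\mathfrak h=H\,ds+w\,dt$. Then
$$d\theta=\Gamma^*\alpha+\lambda\mathfrak h,\qquad d\mathfrak h=F^*\Omega\tag{3.2}$$
hold on $N\times B$ modulo forms pulled back from $B$. Indeed, in each equation the difference of the two sides and its exterior derivative are annihilated by vectors tangent to $N$.

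If $\lambda\neq0$, we may *define* $\mathfrak h$ by the first equation, and then both hold exactly. So for $\lambda\neq0$ every path of graded Lagrangians has a *canonical Hamiltonian*, with no ambiguous constant.

The normal spaces are Lagrangian, so $F^*\Omega(D_s,D_t)=0$. The second equation of (3.2) gives
$$D_tH=D_sw.\tag{3.3}$$
This is exact for canonical Hamiltonians, and in general holds up to a function of $(s,t)$.

### 3.2. The damped flow

In this subsection $\Sigma$ is the round sphere of curvature $\lambda\in(0,1]$ and $X=\Sigma\times\Sigma$. A constant is *universal* if it does not depend on $\lambda$. The pair $(X,Z)$ is homogeneous along $Z$, and in normal coordinates at a point of $Z$ it depends smoothly on $\lambda\in[0,1]$. Hence the objects $\nu,q,\chi$ below depend smoothly on $\lambda$, and all their derivatives have universal bounds.

Let $\eta:\operatorname{Gr}\to[-1,1]$ be the value of $\omega_1+\omega_2$ on an oriented orthonormal basis of the plane. It equals $1$ on $\Gamma(Z)$. Fix a universal $\epsilon_0\in(0,1)$ such that the $\epsilon_0$-neighborhood $\mathcal V$ of $\Gamma(Z)$ in $\operatorname{Gr}$ is tubular and $\eta>1/2$ on $\mathcal V$. We use the following data.

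- $\nu$ is the primitive of $-\Omega$ on the $1$-neighborhood of $Z$ given by the Poincaré lemma along normal geodesics. It vanishes along $Z$.
- $q:\mathcal V\to\mathbb R$ satisfies $dq=\alpha-\lambda\nu$ and $q=0$ on $\Gamma(Z)$. It exists because $\alpha-\lambda\nu$ is closed and restricts to zero on $\Gamma(Z)$.
- $\chi:\operatorname{Gr}\to[0,1]$ is a fixed smooth function of the distance to $\Gamma(Z)$. It equals $1$ at distance at most $\epsilon_0/4$ and $0$ at distance at least $\epsilon_0/2$.
- $\beta:\mathbb R\to[-2,2]$ is smooth and non-decreasing, with $\beta(z)=z$ for $|z|\le1$ and $\beta'(z)=0$ for $|z|\ge2$.

For a graded Lagrangian define, on the open set where $\Gamma\in\mathcal V$,
$$z=\lambda^{-1}(\theta-q\circ\Gamma).$$
This is an action function. By (3.2), in any graded family with canonical Hamiltonians,
$$dz=F^*\nu+\mathfrak h.\tag{3.4}$$

Let $c>0$ be a small universal constant, fixed in the next subsection.

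**Definition 3.1.** A path $(L_t,\theta_t)$ of graded Lagrangians solves the ***damped flow*** if its canonical Hamiltonian is
$$w=\theta-c\,\chi(\Gamma)\,\beta(z).$$

The graded diagonal $(Z,0)$ is a stationary solution. By the *undamped flow* we mean mean curvature flow of Lagrangians that admit gradings, in any $X$. For this flow $w=\theta$.

### 3.3. Linearization

Write $d\chi(v,S)=\langle\chi_h,v\rangle+\langle\chi_v,S\rangle$, and set
$$a=\operatorname{Id}-c\beta\chi_v,\qquad b=-c\beta\chi_h-c\chi\beta'\nu^\sharp,\qquad \kappa=c\chi\beta'\ \ge 0 .$$
These are smooth functions of $(\Gamma,z)$ with universally bounded derivatives. They are locally independent of $z$ where $|z|\ge2$. We fix $c\in(0,1]$ so that $\frac12\le a\le\frac32$. For the undamped flow we put $a=\operatorname{Id}$, $b=0$, $\kappa=0$. Define
$$\mathcal PH=a^{ij}\nabla_i\nabla_jH+\langle b,J\nabla H\rangle+(\lambda-\kappa)H .$$

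**Lemma 3.2.** *The velocity of either flow is*
$$J\nabla w=a^{ij}A_{ij}+Jb^\top,\tag{3.5}$$
*where $b^\top$ is the tangential part of $b$. If $L_{s,t}$ is a Hamiltonian family of solutions, its Hamiltonian in the $s$ direction satisfies*
$$D_tH=\mathcal PH.\tag{3.6}$$
*For the damped flow $H$ is the canonical Hamiltonian, and also $D_tw=\mathcal Pw$. For the undamped flow, (3.6) holds for a suitable normalization of $H$, which may be prescribed at $t=0$.*

*Proof.* Consider the damped flow. Let $Y$ be tangent to $N\times B$, with $\Gamma_*Y=(v,S)$. By (3.2) and (3.4),
$$dw(Y)=\langle a,S\rangle+\langle b,v\rangle+(\lambda-\kappa)\mathfrak h(Y).$$
Now use (3.1). Taking $Y$ tangent to $N$ gives (3.5). Taking $Y=D_t$ gives $D_tw=\mathcal Pw$. Taking $Y=D_s$ gives $D_sw=\mathcal PH$, and (3.6) follows from (3.3).

For the undamped flow the same computation gives (3.6) up to a function of $(s,t)$. We remove this by adding to $H$ the solution of a linear ODE in $t$. ∎

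Define
$$|H|_*=\max(\max H,0)+\max(-\min H,0).$$
This dominates both $\sup|H|$ and $\operatorname{osc}H$, and it equals $\operatorname{osc}H$ if $H$ vanishes somewhere. Since $\kappa\ge0$, the maximum principle applied to $\pm H$ shows that for solutions of (3.6),
$$e^{-\lambda t}|H|_*\ \text{ is non-increasing in } t.\tag{3.7}$$
On a time interval where $\kappa\equiv c$, the same holds for $e^{(c-\lambda)t}|H|_*$.

A *unit family* is a smooth Hamiltonian family of solutions $L_{s,t}$, $(s,t)\in[0,\ell]\times[0,T]$, with $H$ as in (3.6) and $|H|_*\le1$ at $t=0$.

If $L,L'\in\mathcal L$ and $d(L,L')<\ell$, there is an undamped unit family with $L_{0,0}=L$ and $L_{\ell,0}=L'$, for any $T$. To obtain it, parametrize a path of length less than $\ell$ by $[0,\ell]$ with speed at most $1$, give $H$ mean zero, and apply $\Phi_t$.

### 3.4. The main lemma and first consequences

**Lemma 3.3.** *Given $K,T>0$, there are constants $\Lambda,C_0,C_1,\dots$ with the following property. Let $L_{s,t}$, $t\le T$, be a unit family for either flow, with $t|A|^2\le K$ on $L_{0,t}$ for all $t$. Then whenever $\sigma:=t-\Lambda s>0$, we have on $L_{s,t}$*
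$$|\nabla^jA|\le C_j\sigma^{-(j+1)/2},\qquad|\nabla^jH|\le C_j\sigma^{-j/2}\qquad(j\ge0).\tag{3.8}$$
*The constants depend only on $K$, $T$ and $X$. For the damped flow they depend only on $K$ and $T$.*

No bound is assumed on the geometry of $L_{s,0}$ for $s>0$.

*Proof of Theorem 1.2.* Part 1 follows from (3.7), since the path $s\mapsto L_{s,t}$ in a unit family has length at most $e^{\lambda t}\ell$.

For part 2, fix $T>0$ and let $L^k\to L$ in the Hofer metric. Join $L$ to $L^k$ by unit families with $\ell_k\to0$. The hypothesis of Lemma 3.3 holds with a single $K$, since it concerns only the flow of $L$. For large $k$ we have $\sigma\ge T/2$ along the whole path $s\mapsto L_{s,T}$.

By (3.1) and (3.8), the points, tangent planes and induced metrics change at bounded rates along $D_s$ on this path. Hence $\Phi_TL^k$ is the graph of a normal vector field over $\Phi_TL$ that tends to zero in $C^1$. The bounds on $\nabla^jA$ bound these fields in every $C^j$, so they tend to zero in $C^\infty$. Thus $\Phi_T:\mathcal L_{\mathrm H}\to\mathcal L_\infty$ is continuous. Joint continuity follows from $\Phi_t=\Phi_{t-T}\circ\Phi_T$ for $t>T$.

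For part 3, note that the identity $\mathcal L_\infty\to\mathcal L_{\mathrm H}$ is continuous. Together with part 1, this shows that $\Phi:[0,\infty)\times\mathcal L_{\mathrm H}\to\mathcal L_{\mathrm H}$ is continuous. So $U$ is covered by Hofer open sets $W$ with $\Phi([0,\tau_W]\times W)\subset U$ for some $\tau_W>0$. A partition of unity gives a Hofer continuous $\tau:U\to(0,\infty)$ such that $\Phi_tL\in U$ for all $t\le\tau(L)$.

By part 2, the map $L\mapsto\Phi_{\tau(L)}L$ is continuous from $U_{\mathrm H}$ to $U_\infty$. It is a homotopy inverse to the identity, because the homotopy $\Phi_{u\tau(L)}L$, $u\in[0,1]$, is continuous in each of the two topologies. ∎

*Proof of Theorem 1.4.* The great circle $Z$ has a contractible neighborhood $W$ in $\mathcal E_\infty$, consisting of graphs of small exact forms in a Weinstein chart. Since $\Phi_1Z=Z$, Theorem 1.2 gives $\rho_1>0$ such that $\Phi_1$ maps the Hofer $\rho_1$-ball about $Z$ into $W$. The inclusion of this ball into $\mathcal E_\infty$ is homotopic to $\Phi_1$, so it is null-homotopic. The same holds for every $\rho_1$-ball, since $\operatorname{Ham}(S^2)$ acts transitively on $\mathcal E$ by isometries. ∎

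## 4. Proof of Lemma 3.3

We propagate a curvature bound in the direction of $s$. This loses derivatives, and we pay for them by letting the waiting time $\Lambda s$ grow. The same kind of moving weight appears in the abstract Cauchy–Kovalevskaya theorem [11].

By (3.7), $|H|\le e^{|\lambda|T}$ throughout the family. Let $\Lambda>0$ be arbitrary for now, and set
$$Q=(t-\Lambda s)|A|^2 .$$
This is a smooth function on the compact space $N\times[0,\ell]\times[0,T]$. Call $s$ *good* if $Q\le K+1$ on $N\times\{s\}\times[0,T]$.

Suppose $s$ is good and $\sigma=t-\Lambda s>0$. Then $|A|^2\le2(K+1)/\sigma$ on $L_{s,t'}$ for all $t'\in[t-\sigma/2,t]$. So Lemma A.1 applies at time $t$ with
$$r^2=\frac{\sigma}{2(K+1)(T+1)} .$$
It gives (3.8) at $(s,t)$, with constants $C_j$ that *do not depend on $\Lambda$*. It remains to choose $\Lambda$ so that every $s$ is good.

Under a normal variation $V$ one has
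$$D_s|A|^2=2\langle A^{ij},\nabla^\perp_i\nabla^\perp_jV\rangle+A*A*A*V+A*\operatorname{Rm}_X*V,$$
where $*$ denotes a linear combination of contractions. Here $V=J\nabla H$, and $J$ identifies the tangent and normal connections. Hence
$$\big|D_s|A|^2\big|\le C|A|\big(|\nabla^3H|+(1+|A|^2)|\nabla H|\big).$$
At a good $s$ with $0<\sigma\le T$, the bounds (3.8) give
$$\big|D_s|A|^2\big|\le C'\sigma^{-2},\tag{4.1}$$
with $C'$ independent of $\Lambda$. Set $\Lambda=C'+1$.

At $s=0$ we have $Q\le K$. Suppose that $Q$ reaches the value $K+1$, and let $p$ be a point where it does so with the least value $s_1>0$ of $s$. Then $s_1$ is good and $\sigma>0$ at $p$. Following $D_s$ backwards from $p$ keeps $t$ fixed and lowers $s$, so $D_sQ\ge0$ at $p$. But (4.1) gives
$$D_sQ=-\Lambda|A|^2+\sigma D_s|A|^2\le\frac{C'-\Lambda(K+1)}{\sigma}<0$$
at $p$. This is a contradiction, so every $s$ is good. ∎

## 5. Construction of the damped flow

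**Proposition 5.1.** *Let $0<\lambda\le1$. The damped flow starting at any graded graph of an element of $\operatorname{Ham}(S^2)$ exists for all time, is unique, and consists of graded graphs. It depends smoothly on $\lambda$ and on smooth parameters in the initial data.*

*Proof.* In this proof constants may depend on $\lambda$ and on the solution.

*Step 1: short time existence.* Take a Weinstein chart about the initial datum $(L,\theta)$, with Liouville form $\nu'$ satisfying $d\nu'=-\Omega$. Near $\Gamma(L)$ write $\alpha-\lambda\nu'=dq'$, with $q'\circ\Gamma=\theta$. The nearby graded Lagrangians are exactly the pairs
$$(\operatorname{graph}du,\ q'\circ\Gamma+\lambda u)$$
for small functions $u$ on $L$. The canonical Hamiltonian of a path of such pairs is $u_t$.

The flow is thus a scalar equation $u_t=w(x,u,du,\nabla^2u)$. Its linearization has principal part $a$, so it is strictly parabolic. This gives local existence, uniqueness and smooth dependence. Suppose that the maximal time of existence $T_*$ is finite.

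*Step 2: the solution remains a graph.* Near a point of spacetime where $\eta<1/2$, the damping vanishes and the motion is mean curvature flow. There Wang's pointwise identity [19, Section 2] applies:
$$D_t\eta=\Delta\eta+\eta\big(2|A|^2-|\operatorname{tr}A|^2\big)+\lambda\eta(1-\eta^2).$$
The last two terms are non-negative when $\eta\ge0$. By the maximum principle,
$$\eta\ge\min\big(\tfrac12,\ \min_L\eta\big)>0 .$$
Since $\omega_1=\omega_2$ on $L_t$, both projections $L_t\to S^2$ are coverings, hence diffeomorphisms. So $L_t$ is the graph of some $\phi_t\in\operatorname{Ham}(S^2)$. On a graph $\eta=2(2+|d\phi_t|^2)^{-1/2}$, so $d\phi_t$ is uniformly bounded.

*Step 3: $w$ is Hölder continuous.* Since $D_tw=\mathcal Pw$, the function $w$ is bounded on $[0,T_*)$. Let $x^k$ be local coordinates on the first factor, regarded as functions on $X$, and let $e_i$ be an orthonormal frame of $L_t$. By (3.5), the terms containing $A$ cancel in
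$$(D_t-a^{ij}\nabla_i\nabla_j)x^k=dx^k(Jb^\top)-a^{ij}\operatorname{Hess}_Xx^k(e_i,e_j).\tag{5.1}$$
So this expression is bounded. By the chain rule, $w$ as a function of $(x,t)$ satisfies
$$w_t=\hat a^{kl}w_{kl}+\hat b^kw_k+(\lambda-\kappa)w,\qquad\hat a^{kl}=a(\nabla x^k,\nabla x^l),$$
with bounded coefficients. This equation is uniformly parabolic by Step 2. The Krylov–Safonov theorem [6] gives interior Hölder bounds for bounded solutions of such equations. Hence $w$ is uniformly Hölder on $S^2\times[T_*/2,T_*)$.

*Step 4: the curvature is bounded.* Otherwise there are $t_m\to T_*$ and $p_m\in L_{t_m}$ with
$$r_m^{-1}:=|A|(p_m,t_m)=\max_{t\le t_m}\max_{L_t}|A|\to\infty .$$
Dilate by $r_m^{-1}$ in normal coordinates at $p_m$. By Step 2 and Lemma A.1, a subsequence of the dilated maps $\phi_{t_m}$ converges smoothly on compact sets to a map $\psi:\mathbb R^2\to\mathbb R^2$. Its differential is bounded, and its graph has $|A|=1$ at the origin. We may assume that the coefficients $a$ converge too.

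After dilation, $w$ has bounded Hessian by Lemma A.1, and its oscillation on compact sets tends to zero by Step 3. So its gradient tends to zero. The term $b$ also scales to zero. Thus (3.5) becomes $a^{ij}A_{ij}=0$ in the limit. Equivalently, each component of $\psi$ solves a uniformly elliptic equation $\hat a^{kl}\psi_{kl}=0$ on the plane.

For such equations in two variables, the Morrey–Nirenberg estimate [3, Theorem 12.4] gives $\gamma>0$ and $C$, depending only on the ellipticity, such that
$$R^{1+\gamma}[d\psi]_{C^\gamma(B_{R/2})}\le C\sup_{B_R}|\psi| .$$
The right side is $O(R)$. Letting $R\to\infty$ shows that $\psi$ is affine, a contradiction.

So $|A|$ is bounded. By Lemma A.1 and Steps 2 and 3, the graded graphs and their velocities are bounded in every $C^j$. They converge smoothly to a graded graph as $t\to T_*$, and Step 1 extends the flow past $T_*$. Hence $T_*=\infty$. ∎

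## 6. Proof of Theorem 1.1

By part 3 of Theorem 1.2, it suffices to contract $B(\rho)$ in the Hofer topology.

### 6.1. Positive genus

If the genus is at least $2$, then $\lambda<0$ and $\|\Phi_t\phi\|\le e^{\lambda t}\|\phi\|$. So $\Phi_t$, $t\in[0,\infty]$, with $\Phi_\infty\phi=\mathrm{id}$, contracts every ball.

Let $\Sigma$ be a flat torus. Choose $T>1$ so that the equation $h_t=\frac12\Delta_\Sigma h$ divides the oscillation of every solution by at least $4$ in time $T-1$. Consider a unit family with $L_{0,t}=Z$, and apply Lemma 3.3 with $K=1$. For $1\le t\le T$ and small $s$, the Gauss map of $L_{s,t}$ is within $Cs$ of $\Gamma(Z)$, and $A$, $\nabla H$, $\nabla^2H$ are bounded.

In flat coordinates on the first factor the right side of (5.1) vanishes. So, with $g^{kl}$ the inverse of the induced metric, (3.6) reads
$$H_t=g^{kl}H_{kl}=\tfrac12\Delta_\Sigma H+O(s).$$
By Duhamel's formula, $\operatorname{osc}H\le\frac14+O(s)$ at time $T$. Hence there is $\delta>0$, independent of the family, such that $\operatorname{osc}H\le\frac12$ at time $T$ for $s\le\delta$. For the remaining $s$ we have $\operatorname{osc}H\le1$ by (3.7).

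Integrating in $s$ and letting $\ell$ decrease to $\|\phi\|$, we get
$$\|\Phi_T\phi\|\le\max\big(\tfrac12\|\phi\|,\ \|\phi\|-\tfrac\delta2\big).$$
Also $\|\Phi_t\phi\|$ is non-increasing in $t$. So it tends to zero uniformly on each ball, and $\Phi$ again contracts every ball.

### 6.2. Lifting to graded graphs

From now on $\Sigma=S^2$, and $d$ and $\|\cdot\|$ refer to the unit sphere. Rescaling to curvature $\lambda$ leaves the group $G=\operatorname{Ham}(S^2)$ unchanged, and its Hofer distance becomes $d/\lambda$.

Let $\widehat G$ be the space of graded graphs for curvature $\lambda$. It is a principal $\mathbb R$-bundle over $G$. Let $d_*$ be the pseudometric on $\widehat G$ defined by the length $\int|H|_*\,ds$, where $H$ is the canonical Hamiltonian. The projection $(\widehat G,d_*)\to(G,d/\lambda)$ does not increase distances.

**Lemma 6.1.** *This projection has a section $\iota$ that does not increase distances and sends $\mathrm{id}$ to $(Z,0)$.*

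*Proof.* Adding $f(s)$ to the gradings along a path adds $f'/\lambda$ to its canonical Hamiltonian. So the condition that $H$ have mean zero with respect to $\omega_1$ defines a connection on $\widehat G\to G$.

On any family of graded graphs, the connection form is a constant multiple of the fiber integral of $\mathfrak h\wedge F^*(\omega_1+\omega_2)$. By (3.2),
$$d\big(\mathfrak h\wedge F^*(\omega_1+\omega_2)\big)=F^*(\omega_2^2-\omega_1^2)=0 .$$
So the connection is flat. Its holonomy is trivial, since $\pi_1(G)=\mathbb Z/2$ by [16] and Moser's theorem.

Let $\iota$ be the parallel section through $(Z,0)$. Along a lifted path $H$ has mean zero, so $|H|_*=\operatorname{osc}H$. ∎

Gradings are scale invariant, so $\iota$ does not depend on $\lambda$. Let $\Psi^\lambda_t\phi\in G$ be the map underlying the damped flow of $\iota(\phi)$ at time $t$. By Proposition 5.1, Lemma 6.1 and (3.7),
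$$d(\Psi^\lambda_t\phi,\Psi^\lambda_t\psi)\le e^{\lambda t}d(\phi,\psi).\tag{6.1}$$
For fixed $\phi$, the map $\Psi_t^\lambda\phi$ is smooth in $(\lambda,t)$. So $\Psi$ is jointly continuous in $(\lambda,t,\phi)$ for the Hofer topology.

### 6.3. Shortening the initial segment

Set $T=1+2/c$.

**Lemma 6.2.** *There is a universal $\delta>0$ with the following property. If $\lambda\le1/T$, then in every damped unit family with $L_{0,t}=(Z,0)$ we have $|H|_*\le\frac12$ at time $T$ for all $s\le\delta$.*

*Proof.* Apply Lemma 3.3 with $K=1$. Its constants are universal. For $1\le t\le T$ and $s\le1/(2\Lambda)$ we have $\sigma\ge\frac12$, so $H$, $\nabla H$ and $\nabla^2H$ are universally bounded.

By (3.1), the Gauss map of $L_{s,t}$ lies within $Cs$ of $\Gamma(Z)$. In particular it lies in $\mathcal V$ for small $s$. By (3.4),
$$D_sz=H+\nu(J\nabla H),$$
and $z=0$ at $s=0$, so $|z|\le Cs$.

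Thus for a universal $\delta$ we have $\chi=1$ and $\beta'(z)=1$ on all of $L_{s,t}$ whenever $s\le\delta$ and $1\le t\le T$. There $\kappa\equiv c$. By (3.7) and the sentence following it, at time $T$
$$|H|_*\le e^{\lambda T-c(T-1)}\le e^{-1}.\qquad∎$$

Set $\rho_0=\delta/(8T)$.

**Lemma 6.3.** *If $\lambda\le1/T$ and $\|\phi\|\le\rho_0$, then*
$$\|\Psi^\lambda_t\phi\|\le\|\phi\|+\lambda\delta/4\qquad\text{for all }t\ge0 .$$
*Moreover $\|\Psi_t^\lambda\phi\|\to0$ as $t\to\infty$, uniformly in $\phi$ and in $\lambda$ bounded away from zero.*

*Proof.* Let $n(t)$ be the $d_*$-distance from $(Z,0)$ to the damped flow of $\iota(\phi)$ at time $t$. Then
$$\|\Psi^\lambda_t\phi\|\le\lambda n(t),\qquad n(0)\le\frac{\|\phi\|}{\lambda}\le\frac{\delta}{8\lambda T}.$$

Suppose that $m=n(kT)\le\delta/(8\lambda T)$ for some integer $k\ge0$. Since $\lambda T\le1$,
$$(e^{\lambda T}-1)m\le2\lambda Tm\le\delta/4 .$$
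Join $(Z,0)$ to the solution at time $kT$ by a path of $d_*$-length less than $\ell$, where $\ell>m$. Flow it to obtain a unit family, and let $\ell$ decrease to $m$. By (3.7),
$$n(t)\le e^{\lambda T}m\le\min(3m,\ m+\delta/4)\qquad\text{for }kT\le t\le(k+1)T.\tag{6.2}$$
Using Lemma 6.2 on the segment $s\le\delta$ and (3.7) on the rest, we get
$$n((k+1)T)\le\tfrac12\min(m,\delta)+e^{\lambda T}\max(m-\delta,0)\le\max\big(\tfrac m2,\ m-\tfrac\delta4\big).$$

By induction $n(kT)$ is non-increasing. It tends to zero at a rate that depends only on an upper bound for $n(0)$. Both claims now follow from (6.2). ∎

### 6.4. Finishing the proof

Let $0<\rho\le\rho_0$. For $\phi\in B(\rho)$ set
$$\lambda(\phi)=\min\Big(\frac1T,\ \frac{\rho-\|\phi\|}{\delta}\Big).$$
This function is positive and Hofer continuous. The closer $\phi$ is to the boundary of the ball, the larger the sphere on which it flows. Define
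$$h(\phi,t)=\Psi_t^{\lambda(\phi)}\phi\quad(0\le t<\infty),\qquad h(\phi,\infty)=\mathrm{id}.$$

By Lemma 6.3,
$$\|h(\phi,t)\|\le\|\phi\|+\tfrac14(\rho-\|\phi\|)<\rho ,$$
so $h$ takes values in $B(\rho)$. It is Hofer continuous for finite $t$ by Section 6.2. It is continuous at $t=\infty$ by Lemma 6.3, since $\lambda(\phi)$ is locally bounded away from zero. Thus $h$ contracts $B(\rho)$ within itself. This completes the proof of Theorem 1.1. ∎

*Proof of Corollary 1.3.* The first claim follows from Smale's theorem, Moser's theorem and part 3 of Theorem 1.2.

By (6.1), the maps $\Psi^\lambda_t$ extend to the completion $\overline G$, jointly continuously in all variables. The estimates of Lemma 6.3 pass to the limit on the open $\rho_0$-ball. So the formula for $h$ contracts each open ball of radius at most $\rho_0$ in $\overline G$.

Such balls, with centers in $G$, form a basis of $\overline G$, and they meet $G$ in contractible sets. By McCord [10, Theorem 6], a map that is a weak equivalence over each member of a basis is a weak equivalence. Hence $G_{\mathrm H}\to\overline G$ is a weak equivalence.

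In positive genus, the contraction of Section 6.1 extends to the completion in the same way. ∎

## Appendix A. Interior estimates

For mean curvature flow the following lemma is standard. We include the proof to show that the damping does not affect the constants.

**Lemma A.1.** *Let $0<r\le1$. Suppose that $L_t$ solves either flow on $[t_0-r^2,t_0]$, with $|A|\le1/r$ there. Let $H$ solve $D_tH=\mathcal PH$ on this interval. Then at time $t_0$, for all $j\ge0$,*
$$|\nabla^jA|+|\nabla^{j+1}w|+|\nabla^{j+1}a|\le C_jr^{-j-1},\qquad|\nabla^jH|\le C_jr^{-j}\sup|H| ,$$
*where the supremum is over the whole time interval. The constants depend only on $j$ and $X$. For the damped flow they depend only on $j$.*

*Proof.* Multiply lengths by $1/r$ and time by $1/r^2$, leaving the function $z$ unscaled. The bounds on the ambient geometry and on the coefficients persist. Now $|A|\le1$, and by (3.5) the normal speed is bounded. So along $D_t$ the points and the induced metric change at bounded rates.

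Fix $p\in L_{t_0}$, and take normal coordinates at $p$ in which $T_pL_{t_0}=\mathbb R^n\times0$. Let $\epsilon$ be a small constant, let $t_0-\epsilon^3\le t\le t_0$, and let $p_t$ be the trajectory of $p$. The intrinsic $4\epsilon$-ball about $p_t$ is a graph over its tangent plane with slope $O(\epsilon)$. It contains the transport of the $3\epsilon$-ball about $p$, whose points have moved by $O(\epsilon^3)$. So its tangent planes are within $O(\epsilon)$ of $\mathbb R^n\times0$.

Hence this sheet of the flow is the graph of a map $f(x,t)$ over the cylinder $|x|\le\epsilon$, $t_0-\epsilon^3\le t\le t_0$, with
$$|Df|\le C\epsilon,\qquad|D^2f|+|f_t|\le C.$$
By interpolation, $Df$ is Lipschitz in $x$ and $\frac12$-Hölder in $t$. Equation (3.5) takes the form
$$f_t=\tilde a^{ij}f_{ij}+\tilde b,\tag{A.1}$$
where $\tilde a,\tilde b$ are smooth functions of $(x,f,Df,z)$ with controlled derivatives. The matrix $\tilde a$ is uniformly elliptic and is the same for every component of $f$.

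We must control $z$ in the damped case. The Gauss map varies by $O(\epsilon)$ on the cylinder. So for small $\epsilon$, either it avoids the support of $\chi$, and $z$ does not occur in (A.1), or it stays in $\mathcal V$. In the latter case write $F=(x,f)$. Then (3.4) gives
$$z_{x^i}=\nu(F_{x^i}),\qquad z_t=\nu(F_t)+r^2\big(q+\lambda z-c\chi\beta(z)\big).\tag{A.2}$$
Thus $|z_x|\le C$ and $|z_t|\le C(1+|z|)$. If $|z|\ge2$ on the whole cylinder, the coefficients do not depend on $z$. Otherwise $z$ is bounded and Lipschitz on the cylinder.

In every case the coefficients of (A.1) have controlled Hölder norms. The interior Schauder estimates [9], applied to each component, bound $f$ in the parabolic $C^{2,\gamma}$ norm on a smaller cylinder. Whenever $z$ occurs, (A.2) shows that it is as regular as $f$. Iterating, we bound all derivatives of $f$ and of the coefficients. With (3.5) this gives the first estimate.

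On the smaller cylinder, $H$ solves a linear uniformly parabolic equation whose coefficients are bounded with all their derivatives. The Schauder estimates bound its derivatives at $(0,t_0)$ by multiples of $\sup|H|$. Scaling back proves the lemma. ∎
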